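\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{mainthm}[subsubsection]{Main Theorem}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BA}{\mathbb A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CF}{\mathcal F}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CU}{\mathcal U}
\newcommand{\CW}{\mathcal W}
\newcommand{\oZ}{\overline Z}
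\newcommand{\Opg}{\on{Op}^{\on{gen}}}
\newcommand{\LS}{\on{LS}}
\newcommand{\hgt}{\on{ht}}

\begin{document}

\title[The homotopy type of the space of generic opers]{The homotopy type of the space of generic opers:\\ arbitrary connections and bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a connected reductive group and $X$ a smooth projective complex curve. We prove the following.

\smallskip

\noindent(i) The space of non-degenerate generic oper structures on any meromorphic $G$-connection on $X$, reducible or not, is weakly contractible.

\noindent(ii) The same holds in families. In particular, the !-direct image of the dualizing sheaf of the space of generic opers is the dualizing sheaf of the entire stack $\LS_G$.

\noindent(iii) For an irreducible connection, the oper structures of bounded degree already form a highly connected space. The range is linear in the degree, and for $PGL_2$ it is optimal up to an additive constant.
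\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{What is proved here?}

\sssec{}
The Ambidexterity Theorem of \cite{GLC4} identifies the monad of the cuspidal Langlands functor with the relative homology of the space of generic opers. The authors deduce that, over the locus of \emph{irreducible} local systems, this homology is a vector bundle with a flat connection. The geometric Langlands conjecture (GLC) is then equivalent to the assertion that the bundle has rank one, i.e., that the space of generic oper structures on an irreducible local system is homologically contractible. Using \cite{BKS}, they obtain GLC for classical groups.

We strengthen these statements about opers in two directions. Only the spectral side appears below, so we write $G$ for the group that is called $\check G$ in \cite{GLC4}.

\sssec{}
Our first result, Theorem \ref{t:main}, determines the homotopy type of the space $\Opg_\nabla$ of non-degenerate generic oper structures, with no hypothesis on the group or on the connection $\nabla$. This space is weakly contractible, even when $\nabla$ is reducible or has irregular singularities. Moreover, for any family of connections, the total space of opers is weakly equivalent to the base.

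It follows that the relative homology of generic opers is trivial of rank one on all of $\LS_G$ (Corollary \ref{c:LS}). This includes the reducible locus, over which the space of opers is not pseudo-proper.

\sssec{}
Our second result, Theorem \ref{t:bounded}, is quantitative. Let $\nabla$ be irreducible, and suppose that every oper structure of degree $>\ell$ has at least $\nu$ apparent singularities. Then the oper structures of degree $\leq \ell$ form a $(\nu-c)$-connected space. Here $c$ depends only on $G$, the genus and the degree of the polar divisor, and $\nu$ grows linearly with $\ell$.

\ssec{Relation to earlier work}

\sssec{}
Arinkin \cite{Ari} proved that every meromorphic connection has a possibly degenerate oper structure, and asked about non-degenerate ones. Beraldo, Kazhdan and Schlank \cite{BKS} proved homological contractibility of the space of possibly degenerate oper structures, for classical groups and connections without singularities. For the non-degenerate space they computed the $*$-direct image of the dualizing sheaf to $\LS_G$, and left the !-direct image open.

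\sssec{}
GLC was proved by Gaitsgory and Raskin \cite{GLC5}. Through \cite{GLC4}, this gives homological contractibility for every $G$, with coefficients of characteristic $0$, for irreducible connections without singularities. That route gives no information on torsion, the fundamental group, reducible or singular connections, or bounded degree. In \cite[Sect.~0.4]{GLC5} it is asked whether contractibility has an a priori proof. The proof given here does not use automorphic sheaves.

\ssec{How is contractibility proved?}

\sssec{}
For the trivial connection, the torus contracts the opers lying in the big cell. The work is in passing from one connection to another.

\medskip

We first show that the degenerate opers can be removed without changing the homotopy type (Proposition \ref{p:deg}). This lets us use properness and smoothness at the same time. We then show that the homotopy type does not change when simple poles with nilpotent residues are created (Proposition \ref{p:tame}).

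\medskip

Finally, let $e$ be a long root vector and $\eta$ a rational form. A two-parameter family of connections, which only creates poles of this kind, shows that contractibility for $\nabla+\eta e$ implies contractibility for $\nabla$ (Proposition \ref{p:step}). No local analysis of opers at an irregular singularity is needed.

\sssec{}
Several ideas are borrowed. Raising the degree of a section to remove obstructions goes back to Koll\'ar, Miyaoka and Mori \cite{KMM}. Degenerating the connection and using properness is Arinkin's method in \cite{Ari}. The linear algebra in Sect.~\ref{sss:strict} is that of Drinfeld--Sokolov reduction. Lemma \ref{l:negl} adapts an argument of Eilenberg and Wilder \cite{EW}.

\ssec{Contents}

\sssec{}
Sect.~\ref{s:statements} contains the definitions and the statements. In Sect.~\ref{s:proof} we reduce Theorem \ref{t:main} to Propositions \ref{p:deg} and \ref{p:tame}. These are proved in Sect.~\ref{s:props}, using the topological lemmas of Sect.~\ref{s:top} and the gluing construction of Sect.~\ref{s:glue}. Theorem \ref{t:bounded} is proved in Sect.~\ref{s:bounded}.

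\sssec{Conventions}
We work over $\BC$, and complex spaces are reduced. The curve $X$ is smooth, projective and connected, of genus $g_X$, with function field $K$. For us an oper structure is a Borel reduction, as in \cite{Ari,BKS}. It depends only on the adjoint connection, so we assume that $G$ is adjoint, of rank $r\geq1$. For such groups this is also the notion used in \cite{GLC4}.

\section{Statement of the results}\label{s:statements}

\ssec{The space of generic opers}

\sssec{}
Fix opposite Borel subgroups $B,B^-$, and let $N^-\subset B^-$ be the unipotent radical. Let $\alpha_i$ be the simple roots and $f_i\in\fg_{-\alpha_i}$ root vectors. Write $\fn^-=\bigoplus_{j\geq1}\fn^-_j$ for the grading by height, and put $\fg^{(-1)}=\fb\oplus\fn^-_1$.

Every $G$-bundle is trivial at the generic point of $X$, so a meromorphic connection can be written as $\nabla=d+A$ with $A\in\fg\otimes\Omega_K$. For a meromorphic map $g$ to $G$, put
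$$A^g=\on{Ad}(g^{-1})A+g^{-1}dg.$$
A point $z=gB\in(G/B)(K)$ is an \emph{extended oper} for $\nabla$ if $A^g\in\fg^{(-1)}\otimes\Omega_K$. It is an \emph{oper}, or is \emph{non-degenerate}, if in addition the components $\varphi_i$ of $A^g$ along the $f_i$ are all non-zero.

\sssec{}
A \emph{family of connections} over a variety $S$ is one given locally by $\nabla_s=d+a_s/q_s$. Here $a$ and $q$ are regular maps from $S$ to finite-dimensional subspaces of $\fg\otimes\Omega_K$ and $K$, and $q_s\neq0$ for all $s$.

Opers for such a family form a prestack $\Opg_S$ over $S$, as in \cite{Bar,BKS}. A point of it with values in a test scheme $S_1\to S$ is a reduction defined on an open subset of $S_1\times X$ that meets every fiber, up to shrinking this subset. The homotopy type of a prestack is the homotopy colimit of the spaces $S_1(\BC)$ over the affine schemes $S_1$ of finite type mapping to it.

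\sssec{}
We will work with a concrete model. Fix $\infty\in X$, and put $R=\CO(X-\infty)$ and $R_d=H^0(X,\CO(d\cdot\infty))$. Let $V$ be the irreducible representation of highest weight $2\rho$, with highest vector $v_+$, so that $G/B\subset\BP(V)$. For $S'\subset S(\BC)$ set
$$\oZ_d(S')=\{(s,v)\in S'\times(V\otimes R_d-0)\ :\ [v]\in\BP(V)(K)\text{ is an extended oper for }\nabla_s\}.$$
Let $Z_d(S')$ be the non-degenerate locus. The extended oper condition and the vanishing of $\varphi_i$ are given by bihomogeneous equations in $v$ and $q_s\nabla_sv$. Hence $\oZ_d(S)$ is Zariski closed in $S\times(V\otimes R_d-0)$, and $Z_d(S)$ is Zariski open in it.

Let $Z(S')\subset\oZ(S')$ be the unions over $d$, with the colimit topology. For a single connection we write $Z(\nabla)\subset \oZ(\nabla)$.

\begin{lem}\label{l:model}
The map $Z(S)\to\Opg_S$ is an equivalence of homotopy types, and remains so after any base change. The same holds for extended opers.
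\end{lem}

\begin{proof}
It suffices to treat the base change to a test scheme $S_1$, locally on $S_1$. This base change consists of the pairs $(s,v)$ with $v\in V\otimes R-0$ lying on a given line $z_s$. Clearing denominators gives a section $s\mapsto v_0(s)$. Given $d$, choose $h\in R$ whose pole order exceeds $d$. Then $(1-t)v+t\,h\,v_0(s)$ never vanishes, so it deforms the $d$-th piece fiberwise into the section $hv_0$.
\end{proof}

\ssec{Contractibility}

\begin{mainthm}\label{t:main}
For every meromorphic connection $\nabla$, the spaces $Z(\nabla)$ and $\oZ(\nabla)$ are weakly contractible. More generally, let a family of connections over $S$ be given, and let $S'\subset S(\BC)$ be locally closed and semialgebraic. Then $Z(S')\to S'$ and $\oZ(S')\to S'$ are weak homotopy equivalences.
\end{mainthm}

We first derive the consequence for D-modules. Let $\pi:\Opg_G\to\LS_G$ be the projection from the prestack of local systems with a non-degenerate generic oper structure.

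\begin{cor}\label{c:LS}
The map $\pi_!(\omega_{\Opg_G})\to\omega_{\LS_G}$ is an isomorphism of D-modules.
\end{cor}

\begin{proof}
Let $p_d:Y_d\to S$ be an increasing sequence of varieties, whose union maps to $S$ by a homology isomorphism over every semialgebraic open subset. We claim that $\on{colim}\,(p_d)_!\omega\to\omega_S$ is an isomorphism.

View the cones $C_d$ as constructible complexes. Their colimit as sheaves has no compactly supported cohomology on these open subsets, so it vanishes. Constructible sheaves form a Noetherian category, so $C_d\to C_{d'}$ is zero on cohomology sheaves for $d'\gg d$. By finiteness of cohomological dimension, it is zero for still larger $d'$. This proves the claim.

The assertion is local in the smooth topology of $\LS_G$. By \cite{DS} we may therefore consider a family of connections over a variety $S$. The map $Z(S)\to\Opg_S$ is the composite of a $\mathbb G_m$-torsor and an ind-proper map, so base change and the projection formula hold for it. By the claim and the proof of Lemma \ref{l:model}, !-pullback along it is fully faithful. It remains to apply the claim to $Z(S)\to S$.
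\end{proof}

\begin{rem}
In \cite{GLC4}, generic opers are parametrized using the Ran space, which gives the same homology \cite{Bar}. Thus Theorem \ref{t:main} contains \cite[Conjecture 4.5.7]{GLC4} for adjoint groups. Together with \cite[Corollary 4.5.5]{GLC4} and the reduction to this case in \cite[Sect.~2]{GLC5}, it gives a proof of GLC that avoids the multiplicity one argument of \cite{GLC5}.
\end{rem}

\ssec{Opers of bounded degree}

\sssec{}
Let $\nabla$ be a connection on a $G$-bundle $\CP$, with poles bounded by an effective divisor $E$. Assume that $\nabla$ is irreducible, so that every extended oper is non-degenerate.

An oper $z$ extends to a $B$-reduction of $\CP$ on all of $X$. Let $L_\alpha$, for $\alpha>0$, be the line bundles forming the associated graded of $(\fg/\fb)_z$. Then $\varphi_i$ is a non-zero section of $L_{\alpha_i}\otimes\Omega(E)$, and its zeros are the \emph{apparent singularities} of $z$. Put
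$$\deg z=\sum_{\alpha>0}\deg L_\alpha,\qquad n(z)=\sum_i\deg\big(L_{\alpha_i}\otimes\Omega(E)\big).$$
Trivialize $\CP$ on $X-\infty$, and let $Z^{\leq\ell}\subset Z(\nabla)$ be the closed subspace where $\deg z\leq\ell$. Set
$$\nu(\ell)=\min\{n(z):\deg z>\ell\}.$$
Write $2\rho=\sum k_i\alpha_i$ and $k_G=\max k_i$. Each summand of $n(z)$ is non-negative, so
$$\nu(\ell)\geq\frac{\ell-2\sum k_i}{k_G}.$$

\begin{mainthm}\label{t:bounded}
There is a constant $c$, depending only on $G$, $g_X$ and $\deg E$, such that $Z^{\leq\ell}$ is $(\nu(\ell)-c)$-connected for every $\ell$.

For $G=PGL_2$, $X=\BP^1$ and $\CP$ trivial, there are infinitely many $\ell$ for which $Z^{\leq \ell}$ has non-zero reduced homology in degree $\nu(\ell)-\deg E+2$.
\end{mainthm}

\begin{rem}
We do not know whether the range is optimal for other groups. Nor do we determine the topology of the variety of opers of one fixed degree, for which one might expect an analog of Segal's theorem \cite{Se}.
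\end{rem}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

In this section we state two propositions and deduce Theorem \ref{t:main} from them.

\ssec{Two propositions}

\sssec{}
Call a subset of $\oZ(S')$ \emph{saturated} if membership depends only on $(s,[v])$, and if it meets each $\oZ_d(S')$ in a semialgebraic set.

\begin{prop}\label{p:deg}
Let $S'$ be as in Theorem \ref{t:main}, and let $\CW\subset\oZ(S')$ be open and saturated. Then $\CW\cap Z(S')\to\CW$ is a weak equivalence.
\end{prop}

\sssec{}\label{sss:tame}
By a \emph{long root vector} we mean a conjugate of $f_\theta\in\fg_{-\theta}-0$, where $\theta$ is the highest root of a simple factor of $\fg$. Such vectors span $\fg$.

A family $\nabla_\tau$ over an open subset $C\subset\BA^1$ is \emph{tame at $\tau_0$} if, for some finite set $E\subset X$, the following holds for $\tau$ near $\tau_0$.

\begin{enumerate}
\item[(i)] Let $w$ be a coordinate centered at a point of $E$. Then $\nabla_\tau-\nabla_{\tau_0}$ is holomorphic in $(\tau,w)$ and divisible by $w^M$, where $M\geq0$ satisfies
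\begin{equation}\label{e:M}
w^M\fg[\![w]\!]\,dw\subset\nabla_{\tau_0}(\fg[\![w]\!]).
\end{equation}
\item[(ii)] Away from $E$, the only singularities are simple poles along finitely many disjoint holomorphic sections $y(\tau)$. The residue along $y$ is $\lambda_y(\tau)e_y$, where $e_y$ is a long root vector and $\lambda_y$ is holomorphic. We allow $\lambda_y$ to vanish.
\end{enumerate}

\begin{prop}\label{p:tame}
Let the family be tame at $\tau_0$, and let $J\subset C$ be a segment with endpoint $\tau_0$. Then $Z(J-\tau_0)\to Z(J)$ is a weak equivalence.
\end{prop}

Condition \eqref{e:M} can be met uniformly:

\begin{lem}\label{l:formal}
Let $\nabla$ be a connection over $\BC(\!(w)\!)$. For large $M$, the inclusion \eqref{e:M} holds for every connection $\nabla'$ such that $\nabla'-\nabla\in w^M\fg[\![w]\!]dw$.
\end{lem}

\begin{proof}
By the Levelt--Turrittin theorem, over a finite extension the adjoint connection becomes a sum of connections $d+(a+C)\,dw/w$, with $a$ a scalar polar part and $C$ a constant matrix. Solving term by term and averaging over the Galois group, we find $c$ such that
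$$w^j\fg[\![w]\!]dw\subset\nabla(w^{j-c}\fg[\![w]\!])\quad\text{for all large } j.$$
Take $M>c$ in this range. Then $\nabla'\xi=\eta$ is solved by successive approximation, since each step raises the order of the error by at least $M-c$.
\end{proof}

\ssec{Specialization}

\sssec{}
We use two standard facts.

\smallskip

\noindent(T1) A morphism of varieties, together with finitely many closed subvarieties of the source, is topologically locally trivial over a dense Zariski open subset of the target \cite{Ve}.

\smallskip

\noindent(T2) For a proper subanalytic map, the inclusion of a fiber into the preimage of a sufficiently small ball around its image is a homotopy equivalence.

\smallskip

Fact (T2) applies to $\oZ_d(S')\to S'$, since $\oZ_d(S')$ retracts fiberwise onto its unit vectors.

\sssec{}
Consider a family over $C\subset\BP^1$. By (T1), all the $\oZ_d$ are locally trivial outside a countable subset of $C$. Call a segment $J=[\tau_0,\tau_1]$ \emph{good} if $J-\tau_0$ avoids this subset; for $\tau_0=\infty$ a segment means a ray. Given $\tau_0$, this holds for almost every $\tau_1$ such that $J\subset C$.

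For a good segment, (T1) and (T2) show that
\begin{equation}\label{e:sp}
\oZ(\tau_0)\to\oZ(J)\quad\text{and}\quad\oZ(\tau_1)\to\oZ(J-\tau_0)
\end{equation}
are weak equivalences. Combining with Propositions \ref{p:deg} and \ref{p:tame}, we obtain:

\begin{cor}\label{c:tame}
If the family is tame at $\tau_0$ and $J$ is good, then both maps $\oZ(\tau_0)\to\oZ(J)\leftarrow\oZ(\tau_1)$ are weak equivalences.
\end{cor}

\ssec{The trivial connection}

The following is a well-known property of Miura opers, cf.~\cite{Fr}.

\begin{lem}\label{l:cell}
Let $A$ take values in $\fb^-$, over $K$ or over a field of meromorphic germs. Then every non-degenerate oper for $d+A$ lies in the big cell $N^-B/B$.
\end{lem}

\begin{proof}
Write the oper as $g\dot wB$, with $g$ in $B^-$ and $w$ in the Weyl group. Then $A^{g\dot w}$ takes values in $\on{Ad}(\dot w^{-1})\fb^-$. Non-degeneracy gives $w(\alpha_i)>0$ for all $i$, so $w=1$.
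\end{proof}

\sssec{}\label{sss:trivial}
Let $\nabla$ be the trivial connection. Let $\CW\subset\oZ(\nabla)$ be the open subset where the $v_+$-coordinate of $v$ is non-zero. It contains $Z(\nabla)$ by Lemma \ref{l:cell}.

For $t\in[0,1]$, multiply the component of $v$ of weight $2\rho-\beta$ by $t^{\hgt\beta}$. For $t>0$ this is, up to a scalar, the action of a constant element of the torus. We obtain a deformation retraction of $\CW$ onto the contractible space $(R-0)v_+$. By Proposition \ref{p:deg}, both $Z(\nabla)$ and $\oZ(\nabla)$ are weakly contractible.

\ssec{The induction step}

\begin{prop}\label{p:step}
Let $e$ be a long root vector and $\eta\in\Omega_K$. If $\oZ(\nabla+\eta e)$ is weakly contractible, then so is $\oZ(\nabla)$.
\end{prop}

Every connection form is a finite sum of terms $\eta e$. Hence this proposition, Sect.~\ref{sss:trivial} and Proposition \ref{p:deg} prove the first assertion of Theorem \ref{t:main}.

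\sssec{}
To prove the proposition, let $E$ be a non-empty finite set containing the poles of $\nabla$ and $\eta$. Choose $M$ as in Lemma \ref{l:formal} for both $\nabla$ and $\nabla+\eta e$, at all points of $E$. Choose a non-constant $p\in K$ with simple poles, such that $p$ and $p\eta$ vanish to order greater than $M$ along $E$. One can take $p=p_0/(p_0-a)$, where $p_0$ vanishes to high order along $E$ and $a\in\BC$ is general.

Consider the family
$$\nabla_{\alpha,\beta}=\nabla+\frac{\alpha p}{1+\alpha p}\cdot\frac{\beta}{\beta+p}\cdot\eta e,\qquad(\alpha,\beta)\in\BP^1\times\BA^1.$$
Since $p$ is non-constant, the denominators never vanish identically. On the two lines $\alpha=0$ and $\beta=0$ the family is constant, equal to $\nabla$.

\sssec{}\label{sss:edge}
Fix $\beta\neq0$ such that $-\beta$ is a regular value of $p$. The family
$$\nabla+\eta e-\tau\,\frac{p}{\beta+p}\,\eta e$$
is tame at every $\tau\in\BA^1$. It equals $\nabla+\eta e$ at $\tau=0$ and $\nabla_{\infty,\beta}$ at $\tau=1$. Join $0$ and $1$ to a common point by good segments. Corollary \ref{c:tame} then shows that $\oZ(\infty,\beta)$ is weakly contractible.

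In particular, for some $d$ the space $\oZ_d(\infty,\beta)$ is non-empty for uncountably many $\beta$. By properness it is non-empty for $\beta=0$. Thus $\oZ(\nabla)\neq\emptyset$.

\sssec{}\label{sss:pencil}
For the same $\beta$, the family $\alpha\mapsto\nabla_{\alpha,\beta}$ is tame at $\alpha=0$. Indeed, its poles away from $E$ lie at $p=-\beta$ and near the poles of $p$. Near a pole of $p$, in the coordinate $w=1/p$, the coefficient of $\eta e$ is
$$\frac{\alpha\beta w}{(w+\alpha)(\beta w+1)}.$$

Choose $\alpha_1$ so that the segments joining it to $0$ and to $\infty$ are good. By Corollary \ref{c:tame}, any map from a finite complex to $\oZ(0,\beta)$ is homotopic in $\oZ(\BP^1\times\beta)$ to a map into $\oZ(\alpha_1,\beta)$. By \eqref{e:sp} it is then homotopic to a map into $\oZ(\infty,\beta)$, and so it is null-homotopic.

The variety $\oZ_d(\nabla)$ has the homotopy type of a finite complex. Hence for each $d$ there is $d'$ such that
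\begin{equation}\label{e:null}
\oZ_d(\nabla)=\oZ_d(0,\beta)\to\oZ_{d'}(\BP^1\times\beta)
\end{equation}
is null-homotopic.

\sssec{}
By (T1), we can choose $\beta_1$ as in Sect.~\ref{sss:edge} so that all the pairs
$$\big(\oZ_{d'}(\BP^1\times\BA^1),\ \oZ_d(0\times\BA^1)\big),\qquad d'\geq d,$$
are locally trivial over the segment $(0,\beta_1]$. Given $d$, take $d'$ as in Sect.~\ref{sss:pencil} for $\beta_1$. Then \eqref{e:null} is null-homotopic for every $\beta\in(0,\beta_1]$.

For small $\beta$, fact (T2) says that
$$\BP^1\times\oZ_{d'}(\nabla)=\oZ_{d'}(\BP^1\times0)\to\oZ_{d'}(\BP^1\times[0,\beta])$$
is a homotopy equivalence. The family is constant along $\alpha=0$, so the maps \eqref{e:null} for $\beta$ and for $0$ are homotopic in the target. Hence $\oZ_d(\nabla)\to\BP^1\times\oZ_{d'}(\nabla)$ is null-homotopic. Projecting away $\BP^1$, we find that $\oZ_d(\nabla)\to\oZ_{d'}(\nabla)$ is null-homotopic. This proves Proposition \ref{p:step}. \qed

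\ssec{Families}

\sssec{}
We claim that for every $d$ there is $d'$ such that, for \emph{all} $s\in S$, the space $\oZ_{d'}(s)$ is non-empty and $\oZ_d(s)\to\oZ_{d'}(s)$ is null-homotopic.

By Noetherian induction, it suffices to prove this on a dense open subset of an irreducible $S$. Choose $s$ in all the countably many open sets that (T1) provides for the pairs $(\oZ_{d'},\oZ_d)$. Some $d'$ works for this $s$. It then works on the corresponding open set, which is connected.

\sssec{}
Let $\phi:D^n\to S'$ be a map with a lift of its boundary to $\oZ_d(S')$. By the claim, (T2) and compactness, for every $\varepsilon$ there is $\delta$ with the following property: for $s$ in the image of $\phi$, the part of $\oZ_d(S')$ over the $\delta$-ball around $s$ is null-homotopic in the part of $\oZ_{d'}(S')$ over the $\varepsilon$-ball.

Triangulate $D^n$ finely, lift the vertices, and apply this property $n$ times to extend over the skeleta. We obtain a map $D^n\to\oZ(S')$ that extends the given lift, and whose projection is as close to $\phi$ as we wish. The projection is then homotopic to $\phi$ relative to the boundary.

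Thus $\oZ(S')\to S'$ is a weak equivalence. By Proposition \ref{p:deg}, so is $Z(S')\to S'$. This proves Theorem \ref{t:main}. \qed

\section{Topological lemmas}\label{s:top}

\ssec{Sets defined by few equations}

We use the following form of the Andreotti--Frankel theorem for singular spaces; see \cite[Part II, Chapter 4]{GM} and \cite[Sect.~3]{HL}.

\begin{thm}\label{t:Hamm}
Let $Y$ be a closed analytic subset of a neighborhood of a closed ball in $\BC^m$. Suppose that near each point, $Y$ is isomorphic to the zero set of $N-k$ holomorphic functions on an open subset of some $\BC^N$. Then the pair formed by the intersections of $Y$ with the ball and with its boundary is $(k-1)$-connected.
\end{thm}

In terms of stratified Morse theory, the normal Morse data along a stratum of dimension $a$ are $(k-a-1)$-connected, while minus the squared distance has tangential index at least $a$.

\begin{lem}\label{l:push}
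Let $T$ be a complex space. Let $Y$ be the zero set of $c$ holomorphic functions of $(t,b)\in T\times\BC^m$, defined near $T\times0$ and vanishing on it. Let $T_1\subset T$ be locally closed and $T_2\subset T_1$ open, both subanalytic. Let $t\in T_1$, let $\CN$ be a neighborhood of $(t,0)$, and let $-1\leq j\leq m-c-2$.

Then every map $S^j\to T_2$ with image close enough to $t$ is homotopic in $\CN\cap Y|_{T_2}$ to a map that extends to
$$D^{j+1}\to\CN\cap Y|_{T_1}\cap\{b\neq0\}.$$
\end{lem}

\begin{proof}
Choose a contractible open neighborhood $T'$ of $t$ in $T_1$, and $\varepsilon>0$, such that $T'\times\{|b|\leq\varepsilon\}\subset\CN$. Let $Y^\varepsilon$ and $\partial Y^\varepsilon$ be the parts of $Y$ where $|b|\leq\varepsilon$ and $|b|=\varepsilon$.

By Theorem \ref{t:Hamm}, the map $\partial Y^\varepsilon\to Y^\varepsilon$ is $(m-c-1)$-connected over each point of $T'$. By (T2), the same holds over each member of a basis of open subsets of $T'$. A space over $T'$ is the homotopy colimit of the preimages of such a basis \cite[Sect.~4]{DI}, and homotopy colimits preserve connectivity of maps. So the map is $(m-c-1)$-connected over any open subset of $T'$.

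Using this over $T'\cap T_2$, move the given sphere into $\partial Y^\varepsilon$. It bounds in $Y^\varepsilon|_{T'}$, since $T'$ is contractible. Using the connectivity over $T'$, it bounds in $\partial Y^\varepsilon|_{T'}$.
\end{proof}

\ssec{A local criterion}

\sssec{}
Let $\CU\subset\CW\subset\oZ(S')$ be open saturated subsets, and put $\CW_d=\CW\cap\oZ_d(S')$. We measure distances using a metric on $S$ and a Hermitian norm on $V\otimes R$.

A \emph{rescaling} on an open subset $O\subset\CW_d$ is a continuous map $\Theta:O\to\CW_{d'}$ that preserves $s$ and $[v]$. It is \emph{$n$-filling at $x$} if for every $\varepsilon$ there is $\delta$ such that the following holds. For $-1\leq j\leq n$ and every $\gamma:S^j\to\CU\cap O$ with image in the $\delta$-ball around $x$, the map $\Theta\gamma$ extends to a map $D^{j+1}\to\CU\cap\CW_{d'}$ with image in the $\varepsilon$-ball around $\Theta(x)$.

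\begin{lem}\label{l:negl}
Suppose that for all $n$ and $d$, every point of $\CW_d$ has a neighborhood carrying a rescaling that is $n$-filling at all of its points. Then $\CU\to\CW$ is a weak equivalence.
\end{lem}

\begin{proof}
Let $\Theta$ be $n$-filling at $x$, and let $h$ be a continuous map to some $R_a-0$. Then $h\Theta$ is also $n$-filling at $x$: extend $h\circ\gamma$ over the disc by coning it to $h(x)$, and multiply. Choose $\lambda\in V^*$ with $\lambda(v)\neq0$ near $x$. Since $\lambda(v)\Theta(v)=\lambda(\Theta(v))v$, we may assume that each local rescaling is multiplication by a continuous map $h$ to some $R_a-0$.

Let a compact subset of $\CW_d$ be given. Take finitely many such maps $h_i$, and cutoff functions $\psi_i$ supported in their domains, so that the interiors of the sets $\{\psi_i=1\}$ cover the compact set. Choose $h'_i\in R$ outside the span of the values of $h_i$. Multiplication by
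$$\prod_i\big(\psi_ih_i+(1-\psi_i)h_i'\big)$$
is a rescaling on all of $\CW_d$. It is $n$-filling at each point of the compact set, and by compactness $\delta$ can be chosen uniformly. As $R-0$ is contractible, it is homotopic to the inclusion through rescalings.

Now let $\phi:(D^n,S^{n-1})\to(\CW_d,\CU)$ be given. Choose such a rescaling $\Theta_0$ for the image of $\phi$, then $\Theta_1$ for the image of $\Theta_0\phi$, and so on up to $\Theta_n$. Put $\phi_j=\Theta_j\cdots\Theta_0\phi$.

Triangulate $D^n$ finely. We construct maps to $\CU$ from the union of $S^{n-1}$ and the $j$-skeleton, which are close to $\phi_j$ and equal to it on $S^{n-1}$. To pass from $j-1$ to $j$, apply $\Theta_j$ and fill the $j$-simplices. The tolerances are chosen in the reverse order, and the mesh last.

The resulting map $D^n\to\CU$ lies in a fixed $\CW_{d''}$, which is a Euclidean neighborhood retract, and it is arbitrarily close to $\phi_n$. So it is homotopic to $\phi_n$ relative to $S^{n-1}$. Since $\phi_n$ is homotopic to $\phi$ as a map of pairs, the class of $\phi$ is trivial.
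\end{proof}

\section{Gluing of opers}\label{s:glue}

In this section we show that a family of opers can be deformed globally once suitable frames are given near finitely many points.

\ssec{Frames}

\sssec{}\label{sss:setup}
Let $(S,s_0)$ be a germ of a complex space, with a family $\nabla_s=d+A_s$ pulled back from a family over a variety. Let $T\subset S$ be a closed subgerm. Suppose that $t\mapsto v_t\in V\otimes R_d-0$ is holomorphic on $T$, and that $z_t=[v_t]$ is an extended oper for $\nabla_t$. Write $z_0=z_{s_0}$.

Choose a finite set $\Sigma\subset X$ containing $\infty$, the zeros of $v_{s_0}$, and the points near which the family $A_s$ is not holomorphic. If $z_0$ is non-degenerate, we also include the zeros of its components $\varphi_i$.

\sssec{}
A \emph{frame} at $x\in\Sigma$ is a pair $(D,g)$ defined near $(s_0,x)\in S\times X$. Here $D$ is a holomorphic function that is not identically zero on $s_0\times X$, and $g$ is a $G$-valued function, meromorphic with poles along $D=0$. We require:
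\begin{enumerate}
\item[(a)] $A_s$ is holomorphic where $D\neq0$, and $D\cdot A_s^g$ is holomorphic;
\item[(b)] $gB=z_t$ for $t\in T$.
\end{enumerate}
The frame is \emph{strict} if the components of $D\cdot A^g_{s_0}$ along the $f_i$ do not vanish at $x$. Note that $gB$ need not be an oper for $s\notin T$.

\begin{lem}\label{l:frames}
If $S=T$, frames exist. If moreover $z_0$ is non-degenerate, strict frames exist.
\end{lem}

\begin{proof}
Choose a translate $g_0N^-B/B$ of the big cell that generically contains $z_0$, and write $z_t=g_0u_tB$ with $u_t$ in $N^-$. Put $g=g_0u_t$. The poles of $g$ and $A_t$ lie along the zero set of a holomorphic function $P$ that is not identically zero on $s_0\times X$. A large power of $P$ serves as $D$.

Suppose that $z_0$ is non-degenerate. Trivialize $\Omega$ near $x$, and enlarge $P$ so that the $\varphi_i^{\pm1}$ have poles only along $P=0$. Replace $g$ by $ga$, where $a$ is the torus-valued function with $\alpha_i(a)=(P^k\varphi_i)^{-1}$. The components along the $f_i$ become $P^{-k}$. The other components have poles bounded independently of $k$. So $(P^k,ga)$ is a strict frame for large $k$.
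\end{proof}

\ssec{The gluing statement}

\begin{prop}\label{p:glue}
Suppose that a frame is given at every point of $\Sigma$.

\smallskip

\noindent{\em(a)} If $z_0$ is non-degenerate and the frames are strict, there is a holomorphic map $v':S\to V\otimes R_{d'}-0$ such that $[v'_s]$ is an oper for $\nabla_s$, and $[v'_t]=z_t$ on $T$.

\smallskip

\noindent{\em(b)} If $S=T$, there is $c$ with the following property. For every large $m$, there are a germ $Y\subset T\times\BC^m$, defined by $c$ equations and containing $T\times0$, and a holomorphic map $v':Y\to V\otimes R_{d'}-0$, such that $[v'_{t,b}]$ is an extended oper for $\nabla_t$. It equals $z_t$ when $b=0$, and it is non-degenerate when $b\neq0$.
\end{prop}

The proof occupies the rest of this section.

\sssec{}
Choose $x_0\notin\Sigma$, with a coordinate $\zeta$. Near $x_0$, choose a horizontal trivialization $h_s$, holomorphic in $s$, in which $z_0(x_0)=B$. In this trivialization, $z_t=u_tB$ with $u_t$ holomorphic and $N^-$-valued.

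Modify the trivial bundle on $S\times X$ by the frames $g$ near $\Sigma$, and by $h_s\cdot\check\rho(\zeta)^N$ near $x_0$. We obtain a $G$-bundle $\CP_N$. On it, $\nabla_s$ has poles bounded by $D+x_0$, where $D$ now denotes the union of the local divisors. Over $T$, the $z_t$ are everywhere defined $B$-reductions of $\CP_N$.

Near $x_0$, reductions of $\CP_N$ close to $z_0$ have the form $h_suB$, where the height $j$ coordinates of $u\in N^-$ have poles of order at most $Nj$.

\sssec{}
On $s_0\times X$, consider the vector bundles
$$\CF^0_N=(\fg/\fb)_{z_0},\qquad\CF^1_N=(\fg/\fg^{(-1)})_{z_0}\otimes\Omega(D+x_0),$$
formed using $\CP_N$. They are filtered by line bundles whose degrees tend to infinity with $N$. So their $H^1$ vanishes for $N\geq N_0$, say. Put $\Gamma^i_N=H^0(X,\CF^i_N)$.

For $N\geq N_0$, the space $\CM_N$ of reductions of $\CP_N$ near $z_0$ is therefore smooth over $S$, with relative tangent space $\Gamma^0_N$. The extended opers are the zeros of a section of a vector bundle on $\CM_N$ with fiber $\Gamma^1_N$. The relative derivative of this section is the map
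$$L:\Gamma^0_N\to\Gamma^1_N$$
induced by $\nabla_{s_0}$.

Near $x_0$, use the trivialization $h_{s_0}u_{s_0}$. The connection form is then $\varphi=\sum\varphi_if_i$, which is holomorphic, and
\begin{equation}\label{e:L}
(L\xi)_j=d\xi_j+[\varphi,\xi_{j-1}],\qquad j\geq2.
\end{equation}
Here $\xi_j\in\fn^-_j$ may have a pole of order $Nj$, and $(L\xi)_j$ one of order $Nj+1$.

\sssec{}\label{sss:lift}
Reductions parametrized by $\CM_N$ can be represented by vectors in $V\otimes R_{d'}$. Indeed, they define a line subbundle of $V_{\CP_N}$. After a negative twist by a multiple of $D+x_0$, this line bundle maps to $V\otimes\CO$, injectively on each fiber. Twisting by $d'\cdot\infty$ for large $d'$ kills its $H^1$. Hence a non-zero section on the central fiber extends over the germ $\CM_N$.

It therefore suffices to construct the required families inside $\CM_N$.

\sssec{Proof of (a)}\label{sss:strict}
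We show that $L$ is surjective for large $N$.

By \eqref{e:L}, the map $\CF^0_N/\CF^0_{N_0}\to\CF^1_N/\CF^1_{N_0}$ is triangular, and its diagonal entries are given by differentiating polar parts. So it is surjective. Since $H^1(\CF^0_{N_0})=0$, we get $\Gamma^1_N=L(\Gamma^0_N)+\Gamma^1_{N_0}$. As $\Gamma^1_{N_0}$ is finite-dimensional, it now suffices to show that $L$ is surjective on algebraic sections over the affine curve $X-x_0$.

Filter both bundles by height. The operator $L$ raises the filtration by one. On the associated graded it is $\CO$-linear, and is given by the bracket with $\sum\varphi_if_i$. By strictness and the choice of $\Sigma$, each $\varphi_i$ is a nowhere vanishing section of the corresponding line bundle on $X-x_0$. The bracket with a principal nilpotent element maps $\fn^-_j$ onto $\fn^-_{j+1}$. Surjectivity follows by induction on the height.

Thus the locus of opers in $\CM_N$ is smooth over $S$. Its section over $T$ extends to a section over $S$.

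\sssec{Proof of (b)}
Take $N=m$. To the oper equation on $\CM_N$, add the following equations: the polar part at $x_0$ of each simple root coordinate $u_i$ of $u$ equals $\sum_{l=1}^mb_l\zeta^{-l}$. The linearization of this system along $\CM_N/T$ is a map
$$\widetilde L:\Gamma^0_N\to\Gamma^1_N\oplus\BC^{rN}.$$

By Riemann--Roch, $\dim\Gamma^0_N-\dim\Gamma^1_N-rN$ is independent of $N\geq N_0$. If $\xi\in\ker\widetilde L$, then $\xi_1$ is holomorphic at $x_0$, and by \eqref{e:L} so is every $\xi_j$. Hence $\ker\widetilde L\subset\Gamma^0_0$. It follows that $\dim\on{coker}\widetilde L$ is bounded by a number $c$ independent of $N$.

Choose coordinates $\CM_N\simeq T\times\Gamma^0_N$ in which $z_t$ is the zero section, and restrict to a complement of $\ker\widetilde L$. Project the equations onto the image of $\widetilde L$. By the implicit function theorem, the projected system has a unique solution depending holomorphically on $(t,b)$, and this solution is $z_t$ for $b=0$. The remaining equations, at most $c$ in number, define $Y$.

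Near $x_0$, the components of the resulting extended oper along the $f_i$ are the forms $du_i$. For $b\neq0$ they have poles, so they are non-zero. This proves Proposition \ref{p:glue}. \qed

\section{Proofs of Propositions \ref{p:deg} and \ref{p:tame}}\label{s:props}

In both cases we verify the hypothesis of Lemma \ref{l:negl}. Fix $n$ and $d$.

\ssec{Proof of Proposition \ref{p:deg}}

\sssec{}
Put $\CU=\CW\cap Z(S')$, and let $T$ be the germ of $\oZ_d(S)$ at a point of $\CW_d$. Apply Lemma \ref{l:frames} and Proposition \ref{p:glue}(b), with $m\geq c+n+2$. Let $T_1$ be the part of $T$ lying over $S'$, and let $T_2\subset T_1$ be the non-degenerate locus.

The map $v'$ sends $Y|_{T_1}$ to $\CW$, and its restriction to $T_1\times0$ is a rescaling. It sends both $Y|_{T_2}$ and $Y|_{T_1}\cap\{b\neq0\}$ to $\CU$. By Lemma \ref{l:push}, the rescaling is $n$-filling at every point of $T_1$. \qed

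\ssec{Proof of Proposition \ref{p:tame}: the simple poles}

\sssec{}
Put $\CW=Z(J)$ and $\CU=Z(J-\tau_0)$. Near a point of $\CU$, the identity map is $n$-filling by local contractibility. So let $T$ be the germ of $Z_d(C)$ at a point $t_0$ lying over $\tau_0$. We write $\tau=\tau(t)$ for the image of $t\in T$.

We will construct a germ $S\supset T$, with a function $\tau'$ extending $\tau$, and strict frames for $\nabla_{\tau'}$. The constructions of this subsection are made at every moving pole $y$, using the same $m$, $k$ and $b$ for all of them.

\sssec{}
Let $w$ be a coordinate near $y(\tau_0)$, and put $\zeta=w-w(y(\tau))$. The residue is nilpotent, hence non-resonant. So there is a holomorphic family of trivializations $h_\tau(\zeta)$ in which
$$\nabla_\tau=d+\lambda(\tau)f_\theta\,\frac{d\zeta}{\zeta}.$$
By Lemma \ref{l:cell}, we can write $z_t=h_\tau u_tB$ with $u_t=\exp(\sum U_j)$ and $U_j\in\fn^-_j$. Since $f_\theta$ is central in $\fn^-$, the oper condition reads
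\begin{equation}\label{e:local}
u^{-1}du+\lambda(\tau)f_\theta\,\frac{d\zeta}{\zeta}=\sum_i\varphi_if_i\,d\zeta.
\end{equation}
Choose a Weierstrass polynomial $P=P_t(\zeta)$, divisible by $\zeta$, such that all $P\varphi_i$ and $PU_j$ are holomorphic. Let $d_P$ be its degree.

\sssec{}\label{sss:bubble}
Let $m$ and $k$ be positive integers. For $b\in\BC^m$, put $b(\zeta)=b_1\zeta+\dots+b_m\zeta^m$ and
$$\varphi'_i=\varphi_i+\zeta^{-k-m}b(\zeta),\qquad Q=\zeta^{k+m}P.$$
We look for a solution $u'=\exp(\sum U'_j)$ of \eqref{e:local} with $\varphi'_i$ in place of $\varphi_i$, such that $Q^jU'_j$ is holomorphic.

The height $j$ part of the equation has the form $dU'_j=\omega_j$, where $\omega_j$ is determined by the $\varphi'_i$ and the $U'_l$ with $l<j$. Since $dQ/Q\in P^{-1}\Omega$, induction gives $\omega_j\in Q^{-j}P^{-1}\Omega\otimes\fn^-_j$. Now
$$d:Q^{-j}\CO/\CO\to Q^{-j}P^{-1}\Omega/\Omega$$
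is a map of vector bundles on $T$ which is injective at $t_0$. Its cokernel has rank $d_P$. Choose a holomorphic left inverse.

Use Weierstrass division to split functions and forms into polar and holomorphic parts. Define the polar part of $U'_j$ by applying the left inverse to the polar part of $\omega_j$. Define its holomorphic part by integrating that of $\omega_j$, with the same value at $\zeta=0$ as the holomorphic part of $U_j$. Then $dU'_j=\omega_j$ amounts to $d_P\dim\fn^-_j$ holomorphic equations in $(t,b)$. For $b=0$ they are satisfied, and $u'=u_t$.

Collecting the equations for all $j$ and $y$, we obtain a germ $Y\subset T\times\BC^m$ containing $T\times0$. The number $c$ of equations \emph{does not depend on $m$ or $k$}. We now fix
$$m=c+n+2,\qquad k>(r+1)(d_P+m)\ \text{ for all }y.$$

\sssec{}
Put $\psi_i=Q\varphi'_i=\zeta^{k+m}P\varphi_i+Pb(\zeta)$. At $(t_0,0)$ these functions are not identically zero, because $z_{t_0}$ is non-degenerate. For $b\neq0$ we have
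\begin{equation}\label{e:ord}
\on{ord}_{\zeta=0}\psi_i\leq d_P+m.
\end{equation}
Write $\theta=\sum\theta_i\alpha_i$, and set
$$D=P\psi_1\cdots\psi_r,\qquad\Pi=\prod_i(\psi_1\cdots\psi_r\cdot\psi_i)^{\theta_i},\qquad\kappa=(k+m)\hgt\theta.$$
Let $a$ be the torus-valued function with $\alpha_i(a)=(D\varphi'_i)^{-1}$. Then $\theta(a)=\zeta^\kappa/\Pi$, and $D\cdot a^{-1}da$ is holomorphic.

Introduce a new variable $\tau'$ near $\tau_0$, and put $\mu=\lambda(\tau')-\lambda(\tau)$. Introduce also a polynomial $\chi(\zeta)$ with $\chi(0)=0$, of degree at most twice the Weierstrass degree of $\Pi$. Consider
$$g=h_{\tau'}\cdot\exp(\zeta^{-\kappa}\chi f_\theta)\cdot u'\cdot a,$$
where $g$ and $D$ are now evaluated at $\zeta=w-w(y(\tau'))$. For $(t,b)\in Y$, equation \eqref{e:local} gives
$$A_{\tau'}^g=D^{-1}\sum_if_i\,d\zeta+a^{-1}da+\Pi^{-1}\Big(\frac{d\chi}{d\zeta}-\kappa\frac{\chi}{\zeta}+\mu\zeta^{\kappa-1}\Big)f_\theta\,d\zeta.$$
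We impose the condition
\begin{equation}\label{e:chi}
\frac{d\chi}{d\zeta}-\kappa\frac{\chi}{\zeta}+\mu\zeta^{\kappa-1}\equiv0\pmod{\Pi}.
\end{equation}

Let $S$ be the germ at $(t_0,0,\tau_0,0)$ of the space of tuples $(t,b,\tau',(\chi_y)_y)$ such that $(t,b)\in Y$ and \eqref{e:chi} holds for every $y$. Embed $T\subset Y\subset S$ by setting $\tau'=\tau$ and $\chi=0$. The last displayed formula for $A^g_{\tau'}$ shows that $(D,g)$ is a strict frame over $S$ at $y(\tau_0)$.

\sssec{}\label{sss:solve}
We claim that on $Y\cap\{b\neq0\}$, equation \eqref{e:chi} has a solution $\chi=\mu\cdot\chi_1(t,b)$ with $\chi_1$ continuous. A continuous family of surjective linear maps has a continuous right inverse. So it suffices to show that
$$\chi\mapsto\frac{d\chi}{d\zeta}-\kappa\frac{\chi}{\zeta}\pmod\Pi$$
is surjective at each such point.

By Hermite interpolation, this can be checked at each zero of $\Pi$ separately. At a zero other than $\zeta=0$, the operator is non-singular, hence surjective on jets. At $\zeta=0$, it sends $\zeta^l$ to $(l-\kappa)\zeta^{l-1}$. By \eqref{e:ord} and the choice of $k$,
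$$\on{ord}_{\zeta=0}\Pi\leq(r+1)(d_P+m)\hgt\theta<\kappa,$$
so none of the relevant factors $l-\kappa$ vanishes. This proves the claim.

\ssec{Proof of Proposition \ref{p:tame}: conclusion}

\sssec{}
Choose $\Sigma$ as in Sect.~\ref{sss:setup}, containing $E$ and the points $y(\tau_0)$. Let $x\in\Sigma$ be different from the $y(\tau_0)$, with a coordinate $w$. Condition (i) of Sect.~\ref{sss:tame} holds at $x$; if $x\notin E$, it holds with $M=0$.

Let $(D,g)$ be a strict frame at $x$ over $T$, given by Lemma \ref{l:frames}. Choose $l$ so large that $D^l\on{Ad}(g^{-1})$ is holomorphic. By truncating the formal solutions provided by \eqref{e:M}, we find a finite-dimensional space $\Xi$ of $\fg$-valued polynomials in $w$ with two properties. First, $\nabla_{\tau_0}\xi$ is divisible by $w^M$ for $\xi\in\Xi$. Second, the map
$$\xi\mapsto w^{-M}\nabla_{\tau_0}\xi\pmod{D_{t_0}^l}$$
is a bijection from $\Xi$ onto the $\fg$-valued forms modulo $D^l_{t_0}$.

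We have
$$A_{\tau_0}^{\exp\xi}-A_{\tau_0}=\sum_{i\geq0}\frac{(-\on{ad}\xi)^i}{(i+1)!}\nabla_{\tau_0}\xi.$$
Together with (i), this shows that $w^{-M}(A_{\tau'}^{\exp\xi}-A_\tau)$ is holomorphic. By the implicit function theorem, there is a unique germ $\xi(t,\tau')\in\Xi$, vanishing at $(t_0,\tau_0)$, for which this form is divisible by $D^l$. By uniqueness, $\xi=0$ when $\tau'=\tau$. Then $(D,\exp(\xi)g)$ is a strict frame over $S$.

\sssec{}
Proposition \ref{p:glue}(a) now gives a holomorphic map $\Phi:S\to Z_{d'}(C)$ lying over $\tau'$. Let $T_1$ and $T_2$ be the parts of $T$ lying over $J$ and $J-\tau_0$. The restriction of $\Phi$ to $T_1$ is a rescaling. We check that it is $n$-filling at each $t\in T_1$ close to $t_0$. This is clear for $t\in T_2$, so assume that $t$ lies over $\tau_0$.

Take a sphere of dimension at most $n$ in $T_2$, close to $t$. By Lemma \ref{l:push}, it is homotopic in $Y|_{T_2}$ to the boundary of a disc in $Y|_{T_1}\cap\{b\neq0\}$, all within a prescribed neighborhood of $t$. The map $\Phi$ sends this homotopy to $\CU$.

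Now move the disc inside $S$: shift $\tau'$ from $\tau$ by a distance $\varepsilon$ along $J$, away from $\tau_0$, and put $\chi=\mu\chi_1$ as in Sect.~\ref{sss:solve}. The disc is compact, so for small $\varepsilon$ it stays in the prescribed neighborhood. Its boundary lies over $J-\tau_0$ throughout, and for $\varepsilon>0$ so does the whole disc. Applying $\Phi$ gives the required filling in $\CU$. This proves Proposition \ref{p:tame}. \qed

\section{Proof of Theorem \ref{t:bounded}}\label{s:bounded}

We show that opers of large degree only contribute cells of large dimension. All constants $c_i$ depend only on $G$, $g_X$ and $\deg E$.

\ssec{Opers of a fixed degree}

\sssec{}
Let $M$ be the variety of opers for $\nabla$ with prescribed degrees $\deg L_{\alpha_i}$, viewed as everywhere defined $B$-reductions of $\CP$. The number $n(z)$ is constant on $M$; denote it by $n$.

Locally, the space of all $B$-reductions of $\CP$ is defined by $h^1((\fg/\fb)_z)$ equations in a smooth space of dimension $h^0((\fg/\fb)_z)$; see \cite[Sect.~II.1]{Ko}. The oper condition adds at most $h^0((\fg/\fg^{(-1)})_z\otimes\Omega(E))$ equations. Since $\varphi_i\neq0$, the degrees of the $L_\alpha$ are bounded below. So
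$$h^0(L_\alpha\otimes\Omega(E))\leq\deg L_\alpha+c_1.$$
By Riemann--Roch, the terms with $\alpha$ non-simple cancel up to a constant. Thus $M$ satisfies the local hypothesis of Theorem \ref{t:Hamm} with $k=n-c_2$.

\begin{lem}\label{l:affine}
The variety $M$ has a finite filtration by closed subsets whose successive differences are affine and satisfy the local hypothesis of Theorem \ref{t:Hamm} with $k=n-c_3$.
\end{lem}

\begin{proof}
Lift $\CP$ to a central extension of $G$ by a torus, with simply connected derived group. Consider Drinfeld's compactification of the space of $B$-reductions of $\CP$ of the given degree. It is projective over a component $\mathsf P$ of $\on{Pic}(X)^r$. The embedding of the locus of genuine reductions into it is an affine morphism; see \cite[Sect.~3.3]{FGV} and \cite[Theorem 11.6]{BFG}.

Fix $x_0\in X$ and trivialize $\CP$ at $x_0$. For $w$ in the Weyl group, take the product over the fundamental weights $\omega_i$ of the Pl\"ucker coordinates of weight $w\omega_i$, evaluated at $x_0$. This is a section of a line bundle that is ample relative to $\mathsf P$, so its non-vanishing locus is affine over $\mathsf P$. Consequently, the open subset of $M$ where $z(x_0)$ lies in the $w$-translate of the big cell is affine over $\mathsf P$.

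Filter $M$ by the Schubert cell containing $z(x_0)$. Each cell is cut out by at most $\dim G/B$ equations in a translate of the big cell. Refine the filtration using a flag of hyperplane sections of $\mathsf P$. The resulting pieces are affine, and locally they are cut out in $M$ by at most $\dim G/B+rg_X$ equations.
\end{proof}

\ssec{The connectivity estimate}

\sssec{}
Replace $V\otimes R_d$ by the cofinal family $H^0(X,V_{\CP}(d\cdot\infty))$, and keep only unit vectors. This presents $Z^{\leq j}$, up to homotopy, as a union of compact semialgebraic sets $Z^{\leq j}_d$.

For large $d$, the difference $Z^{\leq j}_d-Z^{\leq j-1}_d$ is a sphere bundle over a finite disjoint union of varieties $M$ as above. Its fiber at $z$ consists of the unit sections of the Pl\"ucker line bundle of $z$, twisted by $d\cdot\infty$. For $j>\ell$, all these varieties have $n\geq\nu(\ell)$.

\sssec{}
By Lemma \ref{l:affine}, we pass from $Z^{\leq j-1}_d$ to $Z_d^{\leq j}$ through finitely many compact semialgebraic pairs $Y'\subset Y$. In each of them, $Y-Y'$ is a sphere bundle over a closed subvariety $M'\subset\BC^m$ that satisfies the hypothesis of Theorem \ref{t:Hamm} with $k=\nu(\ell)-c_3$.

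Let $Y''$ be the union of $Y'$ and the part of $Y-Y'$ lying outside a large open ball in $\BC^m$. By (T2), applied to the function $1/(1+|\cdot|^2)$ extended by zero, $Y'\to Y''$ is a homotopy equivalence. The space $Y$ is obtained from $Y''$ by attaching the bundle over the part of $M'$ in the closed ball, along the part over the boundary sphere. Connectivity of pairs is preserved under pullback along fiber bundles and under such attachments. So $(Y,Y')$ is $(\nu(\ell)-c_3-1)$-connected, by Theorem \ref{t:Hamm}.

Passing to the limit in $d$ and $j$, we find that $(Z(\nabla),Z^{\leq\ell})$ is $(\nu(\ell)-c_3-1)$-connected. By Theorem \ref{t:main}, $Z^{\leq\ell}$ is $(\nu(\ell)-c_3-2)$-connected. This proves the first assertion.

\ssec{Optimality}

\sssec{}
Let $G=PGL_2$, $X=\BP^1$ and $\CP$ trivial. Every $B$-reduction is an oper. Those of degree $2k$ form the space $\on{Rat}_k$ of maps $\BP^1\to\BP^1$ of degree $k$, which is smooth and affine of dimension $2k+1$. We have $\nu(2k-1)=2k+\deg E-2$.

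Use homology with coefficients in $\mathbb F_2$. The sphere bundles above have contractible fibers in the limit. Hence, by Poincar\'e duality,
$$H_j(Z^{\leq2k},Z^{\leq2k-1})\simeq H^{4k+2-j}(\on{Rat}_k).$$
This vanishes for $j\leq 2k$. So the strata of degree greater than $2k$ contribute only in degrees at least $2k+3$. As $Z(\nabla)$ is contractible, we get
$$\widetilde H_{2k}(Z^{\leq2k-1})\simeq H^{2k+1}(\on{Rat}_k).$$

\sssec{}
Evaluation at a point fibers $\on{Rat}_k$ over $S^2$, and the fiber is the space of based maps. By \cite{CCMM}, the fiber has the homology of the braid group on $2k$ strands. If $k$ is a power of $2$, the top non-zero $\mathbb F_2$-cohomology of this group lies in degree $2k-1$ \cite{Fu}. The Serre spectral sequence then gives $H^{2k+1}(\on{Rat}_k)\neq0$.

Since $2k=\nu(2k-1)-\deg E+2$, this completes the proof of Theorem \ref{t:bounded}. \qed

\end{document}
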